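\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[de]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bd}{\partial_{\infty}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Out}{Out}

\title{The Gromov boundary of the graph of free splittings of a free product, and its dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
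\maketitle

\begin{abstract}
Let $G=G_1\ast\dots\ast G_k\ast F_N$ be a countable free product. We determine the Gromov boundary of the graph of free splittings of $G$ relative to the $G_i$. Its points are the mixing very small trees that are compatible with no free splitting, up to alignment-preserving bijection. A sequence converges to such a tree $T$ if and only if any two elements with disjoint characteristic sets in $T$ eventually have disjoint characteristic sets along the sequence. The boundaries of the graphs of cyclic and of maximally-cyclic splittings are subspaces of this space. We deduce that all three boundaries have covering dimension smaller than the dimension of the spine of outer space. The bound is $2N-4$ for the free group $F_N$, and it is attained whenever $N=0$.
\end{abstract}

\section*{Introduction}

Klarreich \cite{Kla} proved that the Gromov boundary of the curve graph of a surface is the space of ending laminations, topologized as a quotient of a subspace of Thurston's sphere. Hamenst\"adt \cite{Ham06} described the same topology without measures, using coarse Hausdorff convergence. This second description carries over to the arc graph, whose boundary also contains laminations supported on proper subsurfaces (this is due to Schleimer, see \cite{PO}). Gabai \cite{Gab} bounded the dimension of ending lamination spaces, and computed it for punctured spheres.

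For $\Out(F_N)$, the main counterparts of these graphs are the free factor graph $FF_N$, the cyclic splitting graph $FZ_N$ and the free splitting graph $FS_N$. All three are hyperbolic \cite{BF14,Man,HM13}. The boundary of $FF_N$ was found by Bestvina--Reynolds \cite{BR} and Hamenst\"adt \cite{Ham12}. That of $FZ_N$ was found by Hamenst\"adt \cite{Ham12} and by Horbez \cite{Hor16}, who treated all countable free products. Both boundaries are quotients of subspaces of the boundary of outer space.

The graph $FS_N$ maps coarsely onto the other two, and its boundary is less well understood. The preprint \cite{Ham12} proposes a description of it as a similar quotient. Bestvina--Horbez--Wade \cite{BHW} later pointed out that it does not arise in this way (see Example \ref{not-quotient}), and left it aside. Bestvina, Feighn and Reynolds have announced a description in lectures \cite{Fei}; we know of no written account, and have not been able to compare it with ours. Handel and Mosher \cite{HM19,HM26} have characterized the loxodromic automorphisms as those with a filling lamination.

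\medskip

We work in the setting of \cite{Hor16}. Let $G=G_1\ast\dots\ast G_k\ast F_N$, where the $G_i$ are nontrivial countable groups, and let $\F$ be the set of their conjugacy classes. We assume throughout that $k+N\ge 3$ or $(k,N)=(0,2)$; otherwise the graphs considered here are bounded or empty. We write $FS$, $FZ$ and $FZ^{max}$ for the graphs of free, cyclic and maximally-cyclic splittings of $G$ relative to $\F$. We write $\OO$ for the unprojectivized outer space of $(G,\F)$, and $\Ob$ for its closure in the axes topology.

Call a tree $T\in\Ob$ \emph{filling} if it is mixing and compatible with no free splitting, and let $\M$ be the set of filling trees. Write $T\sim T'$ if there is an equivariant alignment-preserving bijection from $T$ to $T'$. For $g\in G$, let $C_T(g)$ be the axis or the fixed set of $g$ in $T$, and put
$$D(T):=\{(g,h)\in G\times G \mid C_T(g)\cap C_T(h)=\emptyset\}.$$
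The \emph{separation topology} on the set of trees has as a basis the sets $\V(E):=\{S\mid E\subseteq D(S)\}$, with $E\subseteq G\times G$ finite. Thus $S_n$ converges to $T$ in this topology if and only if every pair in $D(T)$ eventually lies in $D(S_n)$.

\begin{theo}\label{main}
There is a unique map $\partial\phi:\M\to\bd FS$ such that, for all $T\in\M$, a sequence of free splittings converges to $\partial\phi(T)$ if and only if it converges to $T$ in the separation topology. Moreover:
\begin{enumerate}
\item If $\M$ is given the separation topology, then $\partial\phi$ induces an $\Out(G,\F)$-equivariant homeomorphism $\M/{\sim}\to\bd FS$.
\item For $T,T'\in\M$, we have $T\sim T'$ if and only if $T$ and $T'$ are compatible, if and only if $D(T)=D(T')$.
\item For $T\in\M$ and $T'\in\Ob$, we have $D(T)\subseteq D(T')$ if and only if every sequence in $\OO$ that converges to $T'$ in the axes topology converges to $\partial\phi(T)$ in $FS\cup\bd FS$.
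\end{enumerate}
\end{theo}

The inclusion in (3) holds whenever $T'$ collapses onto $T$, and every $\Z$-averse tree of \cite{Hor16} collapses onto a filling tree. So $\partial\phi$ extends the boundary maps of \cite{Hor16}: the spaces $\bd FZ$ and $\bd FZ^{max}$ are subspaces of $\M/{\sim}$ (Corollary \ref{cyclic}).

\medskip

Our second theorem concerns covering dimension. Let $s$ be the dimension of the spine of outer space, so that $s=2N+k-2$ if $k\ge1$, and $s=2N-3$ if $k=0$.

\begin{theo}\label{dimension}
The spaces $\bd FS$, $\bd FZ^{max}$ and $\bd FZ$ have covering dimension at most $s-1$. If $N=0$, then all three have dimension exactly $s-1=k-3$.
\end{theo}

Horbez \cite{Hor16} bounded the cohomological dimension of $\bd FZ$ by $3N+2k-5$, and left open the finiteness of its covering dimension. For free groups, Bestvina--Horbez--Wade \cite{BHW} obtained the bounds $3N-5$ for $\bd FZ_N$, $2N-2$ for $\bd FF_N$, and $2N-3$ for the boundary of the intersection graph. The last two spaces embed in the first, so Theorem \ref{dimension} lowers all three bounds to $2N-4$ when $N\geq 3$. We know of no earlier bound for $\bd FS_N$. We do not prove that $s-1$ is attained when $N\ge1$, except in the trivial case $G=F_2$.

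\medskip

Let us comment on the proofs. The limiting argument used in \cite{Hor16} to reach infinity is not available, because a filling tree can be compatible with a tree that is compatible with a free splitting. We replace it by a nesting property in the spirit of Masur--Minsky \cite{MM}. It comes from the subgroup generated by the self-overlaps of an arc, an idea close to the filling paths of Handel--Mosher \cite{HM26}. Sets like $D(T)$ appear in Guirardel and Levitt's study of compatibility \cite{GL17}.

Surjectivity of $\partial\phi$ cannot be proved by taking limits in $\Ob$, as these may retain no information about the boundary point. Instead we encode the edges of a free splitting by finite sets, and show that along folding paths heading to a boundary point, some of these sets stabilize. This uses versions of the mixed regions of Bestvina--Feighn \cite{BF14b} and of the combing of Handel--Mosher \cite{HM13}.

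For Theorem \ref{dimension}, we sort trees by their singular points, as in \cite{BHW}, but we only need to deduce that the boundary is countable-dimensional. A method of Haver \cite{Hav} then maps the boundary into outer space with small fibers. The final gain of one dimension follows Bestvina--Mess \cite{BM}.

\paragraph*{Structure of the paper.} Section \ref{sec-background} collects background. Section \ref{sec-filling} studies the neighborhoods of a filling tree, and Section \ref{sec-taut} contains the combinatorics of folding paths. Theorem \ref{main} is proved in Section \ref{sec-boundary}, and Theorem \ref{dimension} in Section \ref{sec-dim}.

\section{Background}\label{sec-background}

\subsection{Free splittings and outer space}

A \emph{tree} is an $\mathbb{R}$-tree with an isometric $G$-action in which each $G_i$ fixes a point. Maps between trees are equivariant. A map $f$ is \emph{alignment-preserving} if it sends every segment $[x,y]$ onto $[f(x),f(y)]$. Two trees are \emph{compatible} if some tree has alignment-preserving maps onto both. Arcs are nondegenerate, and two subtrees \emph{overlap} if they share an arc.

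A \emph{free splitting} is a nontrivial minimal simplicial tree with trivial edge stabilizers. Its \emph{vertices} are its branch points and its points with nontrivial stabilizer, and its \emph{edges} are the segments these bound. No edge is inverted, and there are at most $m_0:=3(k+N)$ orbits of vertices and of edges. Edges of a subdivision are called \emph{edgelets}. A \emph{collapse} is an alignment-preserving map that becomes simplicial after subdividing, edgelets being allowed to map to points. We use the model of $FS$ whose vertices are all free splittings, two being adjacent when one is a collapse of the other. Its metric is denoted by $d$.

Vertex stabilizers of free splittings are \emph{free factors}; we also include the trivial group. Free factors are closed under intersection, and a strictly increasing chain of them has at most $k+N$ terms. A free splitting is \emph{Grushko} if its nontrivial vertex stabilizers are the conjugates of the $G_i$. Every free splitting is a collapse of a Grushko one. The space $\OO$ consists of the metric Grushko splittings, which we also regard as vertices of $FS$. We write $\vol(S)$ for the total length of $S/G$. The \emph{axes topology} is that of pointwise convergence of translation lengths $\|g\|$.

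\begin{theo}[Horbez \cite{Hor17}, see also \cite{Hor16}, Sections 1.2, 3.1 and 3.3]\label{closure}
The space $\Ob$ consists of the nontrivial minimal very small trees; in particular it contains all nontrivial minimal trees with trivial arc stabilizers. A tree $T\in\Ob$ is irreducible, has finitely many orbits of directions at branch and inversion points, and has point stabilizers of finite Kurosh rank. If $T$ has dense orbits, then its arc stabilizers are trivial, and $T$ is a limit of trees in $\OO$ that admit $1$-Lipschitz maps to $T$.
\end{theo}

We also use bounded cancellation \cite[Proposition 3.12]{Hor16}: if $V\in\OO$, $T\in\Ob$, and $f:V\to T$ is $1$-Lipschitz, then $f([x,y])$ lies in the $\vol(V)$-neighborhood of $[f(x),f(y)]$.

\subsection{Folds}

A \emph{morphism} between free splittings is a map which, after subdividing, sends edgelets onto edgelets. When the target has a metric, we pull it back to the source. A morphism is \emph{optimal} if at every point there are two directions with distinct images. Every morphism factors as a finite sequence of Stallings folds, which may be performed continuously. Each fold lowers the number of orbits of edgelets by one, and moves the minimal subtree by at most $2$ in $FS$. The following is a consequence of \cite[Theorem 2.1]{Hor16}; for free groups see \cite{HM13,BF14b}.

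\begin{theo}\label{hyperbolic}
The graph $FS$ is $\delta$-hyperbolic for some $\delta$. There is $\kappa$ such that every folding sequence of an optimal morphism $V\to S$ is within Hausdorff distance $\kappa$ of every geodesic from $V$ to $S$.
\end{theo}

\subsection{Characteristic sets}

The \emph{bridge} between two disjoint closed subtrees is the shortest arc joining them. A point of valence two cuts a tree into two closed \emph{halves}. The following facts are standard \cite{CM}.

\begin{itemize}
\item[(C1)] The segment $[x,gx]$ meets $C(g)$. We have $x\in C(g)$ if and only if $x\in[g^{-1}x,gx]$.
\item[(C2)] The distance between $C(g)$ and $C(h)$ is $\frac12\max\{0,\|gh\|-\|g\|-\|h\|\}$. If it is positive, the bridge between them lies in $C(gh)$.
\item[(C3)] The set $C(g)$ misses a half $\h$ if and only if $g\h\cap\h=\emptyset$. If the axis of $g$ passes through the point bounding $\h$, then $g$ or $g^{-1}$ maps $\h$ into itself.
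\end{itemize}

By (C1), if $T$ has an alignment-preserving map onto $T'$, then $D(T')\subseteq D(T)$. By (C2), the separation topology is coarser than the axes topology. We say that a property holds \emph{near $T$} if it holds on a neighborhood of $T$ in the separation topology.

For a nonempty finite set $P\subseteq G$, let $[P]_T$ be the convex hull of the sets $C_T(g)$ with $g\in P$. We write \emph{$P|Q$ in $T$} if $[P]_T$ and $[Q]_T$ are disjoint.

\section{Filling trees}\label{sec-filling}

\subsection{Mixing trees and overlap groups}

A tree $T\in\Ob$ is \emph{mixing} if, for every arc $J$, every segment is covered by finitely many translates of $J$. Such a tree has dense orbits, hence trivial arc stabilizers. Every arc contains branch points, since $T$ is not a line, and points of valence two, since branch points are countable. By irreducibility, every direction contains an axis.

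\begin{lemma}\label{stable}
Let $T$ be mixing. If $P|Q$ in $T$, then $P|Q$ in all trees near $T$.
\end{lemma}

\begin{proof}
Cut $T$ at a point $y$ of valence two inside the bridge between $[P]$ and $[Q]$, and let $\h$ be the half containing $[Q]$. By (C3), the closed subtrees $g^{-1}\h$ with $g\in P$ are disjoint from $\h$. The bridges from $y$ to them share an initial arc. Choose a direction $\mathfrak d$ branching off the interior of this arc, and an element $a$ with axis in $\mathfrak d$. Then $\mathfrak d$ misses $\h$ and all the $g^{-1}\h$. By (C1) we have $a\h\subseteq\mathfrak d$, so $ga\h$ misses $\h$ for all $g\in P$. Hence every element of $P':=P\cup\{a\}\cup Pa$ has its characteristic set outside $\h$. Defining $Q'$ symmetrically, we get $P'\times Q'\subseteq D(T)$.

In any tree $S$, the bridge from $C(g)$ to $C(a)$, if there is one, lies in $C(ga)$. So $[P]_S$ is covered by the characteristic sets of the elements of $P'$, and similarly for $Q$. Therefore $P|Q$ in every $S\in\V(P'\times Q')$.
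\end{proof}

A \emph{transverse covering} of a tree is an invariant family of nondegenerate closed subtrees, no two of which overlap, such that every segment is covered by finitely many of them.

\begin{lemma}\label{blowup}
Let $\mathcal Y$ be a transverse covering of a tree $T$, and let $\lambda$ be an equivariant map from $\mathcal Y$ to the vertex set of a free splitting $S$. For each point $x$ lying in at least two members of $\mathcal Y$, let $Z_x\subseteq S$ be the convex hull of $\{\lambda(Y)\mid x\in Y\}$. Form the disjoint union of the $Z_x$, and for each $Y$ identify the copies of $\lambda(Y)$ in all the $Z_x$ with $x\in Y$. The result is a simplicial tree $B$, whose minimal subtree is a free splitting compatible with $T$.
\end{lemma}

\begin{proof}
The incidence graph between the points $x$ and the members of $\mathcal Y$ is a tree \cite[Definition 4.8]{Gui04}. Replace each $x$ by $Z_x$, attaching each $Y\ni x$ at $\lambda(Y)$. This gives a tree $\widehat T$: a conjugate of some $G_i$ that fixes $x$ preserves $Z_x$ and is elliptic in $S$, so it fixes a point of $Z_x$. Collapsing the $Z_x$ gives $T$, and collapsing the members of $\mathcal Y$ gives $B$. The natural map $B\to S$ sends edges onto edges, so $B$ has trivial edge stabilizers and has hyperbolic elements. Finally, the projection from $B$ to its minimal subtree preserves alignment.
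\end{proof}

For an arc $J\subseteq T$, let $H_J$ be the group generated by all $\gamma\in G$ such that $\gamma J$ overlaps $J$.

\begin{prop}\label{overlap}
A mixing tree $T$ is filling if and only if no group $H_J$ is elliptic in a free splitting. In that case, for every $J$, finitely many of the given generators of $H_J$ generate a group that is elliptic in no free splitting.
\end{prop}

\begin{proof}
Suppose that $H_J$ fixes a vertex $v$ of a free splitting $S$. Let $Y$ be the closure of the subtree $H_J J$. If $\gamma Y$ overlaps $Y$, then by countability some $\gamma hJ$ overlaps some $h'J$ with $h,h'\in H_J$, so $\gamma\in H_J$. As $T$ is mixing, the translates of $Y$ form a transverse covering. Lemma \ref{blowup}, with $\lambda(\gamma Y)=\gamma v$, shows that $T$ is not filling.

Conversely, suppose that $\widehat T$ has alignment-preserving maps onto $T$ and onto a free splitting $S$. Every segment of $\widehat T$ is a finite union of intervals, each mapping to a vertex or into an open edge of $S$. So some arc $\widehat J$ maps to a vertex or into an open edge of $S$, and onto an arc $J$ of $T$. If $\gamma J$ overlaps $J$, then $\gamma\widehat J$ meets $\widehat J$. Hence $H_J$ preserves this vertex or edge.

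For the last assertion, exhaust $H_J$ by subgroups generated by finitely many of the given generators. If each of them lies in a free factor, then the smallest such factors form a nondecreasing chain. This chain stabilizes, so $H_J$ lies in a free factor.
\end{proof}

\subsection{Nesting}

\begin{prop}\label{nesting}
Let $T\in\M$, let $\V$ be a neighborhood of $T$ in the separation topology, and let $R\ge0$. For all free splittings $S$ near $T$, the ball of radius $R$ around $S$ in $FS$ is contained in $\V$.
\end{prop}

\begin{proof}
By induction we may take $R=1$ and $\V=\V(\{(g,h)\})$ with $(g,h)\in D(T)$. Refining $S$ can only enlarge $D(S)$, so we only need to consider collapses $S\to S'$.

Let $J$ be the bridge from $C_T(g)$ to $C_T(h)$. Choose $\gamma_1,\dots,\gamma_m$ such that each $\gamma_iJ$ overlaps $J$, and $\langle\gamma_1,\dots,\gamma_m\rangle$ is elliptic in no free splitting. Cutting $T$ inside the overlap, we see that for each $i$ one of the relations
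$$\{g,\gamma_ig\gamma_i^{-1}\}\,|\,\{h,\gamma_ih\gamma_i^{-1}\}\qquad\text{or}\qquad\{g,\gamma_ih\gamma_i^{-1}\}\,|\,\{h,\gamma_ig\gamma_i^{-1}\}$$
holds in $T$. By Lemma \ref{stable}, it holds in all $S$ near $T$. So the bridge $J_S$ from $C_S(g)$ to $C_S(h)$ meets each $\gamma_iJ_S$.

The collapse maps $C_S(g)$ onto $C_{S'}(g)$, and similarly for $h$. If $(g,h)\notin D(S')$, it therefore sends $J_S$ to a point. This point is fixed by all the $\gamma_i$, a contradiction.
\end{proof}

\begin{cor}\label{long}
Let $T\in\M$, let $(g,h)\in D(T)$, and let $M\ge1$. In every free splitting $S$ near $T$, the bridge from $C_S(g)$ to $C_S(h)$ contains at least $M$ edges from each orbit. Moreover, every bounded subset of $FS$ misses some neighborhood of $T$.
\end{cor}

\begin{proof}
Choose $a_1,\dots,a_{M-1}$ whose axes branch off the bridge in $T$ at distinct interior points, in this order. Then $\{g,a_1,\dots,a_{i-1}\}|\{a_i,\dots,a_{M-1},h\}$ in $T$ for $1\le i\le M$. By Lemma \ref{stable} and Proposition \ref{nesting}, if $S$ is near $T$, then these relations hold in every one-edge collapse $S'$ of $S$. The $M$ corresponding bridges in $S'$ do not overlap, each contains an edge, and all lie between $C_{S'}(g)$ and $C_{S'}(h)$. This proves the first assertion.

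Taking $M$ large gives a neighborhood of $T$ that misses any prescribed free splitting. The second assertion now follows from Proposition \ref{nesting}.
\end{proof}

\subsection{Geodesics near a filling tree}

\begin{prop}\label{convex}
Let $T\in\M$, and let $\V$ be a neighborhood of $T$ in the separation topology. There is a free splitting $U_*$ such that, for all free splittings $S$ near $T$, every geodesic from $U_*$ to $S$ lies in $\V$.
\end{prop}

\begin{proof}
Let $E\subseteq D(T)$ be finite. By Proposition \ref{nesting} and Theorem \ref{hyperbolic}, it is enough to find $U_*$ with the following property: for $S$ near $T$, some collapse of $U_*$ has an optimal morphism to $S$ whose folding sequences stay in $\V(E)$.

\emph{Choice of $U_*$.} Let $\epsilon$ be less than a quarter of the distance between $C_T(g)$ and $C_T(h)$, for all $(g,h)\in E$. By Corollary \ref{long} and (C2), the volumes of Grushko trees converging to $T$ tend to $0$. So Theorem \ref{closure} gives $U_*\in\OO$ with $\vol(U_*)\le\epsilon$, and a $1$-Lipschitz map $f:U_*\to T$, which is onto by minimality.

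For $(g,h)\in E$, let $[p,q]$ be the bridge from $C_T(g)$ to $C_T(h)$. Choose vertices $z,w$ of $U_*$ whose images are $\epsilon$-close to $p$ and $q$. Let $K^+$ and $K^-$ be the convex hulls of
$$\{z,gz,gw,g^{-1}w\}\qquad\text{and}\qquad\{w,hw,hz,h^{-1}z\}.$$
The points $p,gp,gq,g^{-1}q$ all project to $p$ on $[p,q]$, and the symmetric statement holds at $q$. By bounded cancellation, $f(K^+)$ and $f(K^-)$ lie in the $2\epsilon$-neighborhoods of the sets of points projecting to $p$ and to $q$. So they are separated by a point $y_{g,h}$ of valence two.

\emph{A map to $S$.} We attach an element $a_v$ to each vertex $v$ of $U_*$. If $v$ has nontrivial stabilizer, take $a_v\ne 1$ in it. For the other vertices, choose hyperbolic elements with $a_{\gamma v}=\gamma a_v\gamma^{-1}$, in such a way that $C_T(a_v)$ and $f(v)$ are on the same side of $y_{g,h}$ whenever $v$ lies in the corresponding $K^\pm$. This is possible because every component of the complement of a finite subset of $T$ contains an axis. For each pair in $E$ we get
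$$\{a_v\mid v\in K^+\}\,|\,\{a_v\mid v\in K^-\}$$
in $T$, and hence in all $S$ near $T$. Define $F:U_*\to S$ by sending each $v$ equivariantly to a vertex of $C_S(a_v)$, and extending linearly. Then
\begin{equation}\label{disjoint}
F(K^+)\cap F(K^-)=\emptyset\quad\text{for all }(g,h)\in E.
\end{equation}

\emph{Tightening.} Among the maps that send vertices to vertices, are linear on edges and satisfy \eqref{disjoint}, choose $F$ to minimize the total combinatorial length of the images of the edges of $U_*/G$. Collapsing the edges on which $F$ is constant gives a morphism $U'\to S$. We claim that it is optimal.

Suppose that all directions at a vertex $v$ of $U'$ have the same image. Then $v$ has trivial stabilizer. Move its image equivariantly to the next vertex in that direction. The image of every edge of $U'$ is replaced by a subsegment, and the total length drops. The image of $K^\pm$ in $U'$ is either a union of edges, or a vertex fixed by $g$ or $h$. So \eqref{disjoint} is preserved, a contradiction.

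\emph{Intermediate trees.} Let $V$ be a term of a folding sequence of $U'\to S$. By \eqref{disjoint}, the images of $K^+$ and $K^-$ in $V$ are separated by an interior point $y$ of an edge. By (C1), the set $C_V(g)$ meets the image of $K^+$. It does not contain $y$, by (C3), because $w\in K^-$ and $g^{\pm1}w\in K^+$. Symmetrically, $C_V(h)$ lies strictly on the other side of $y$. Thus $V\in\V(E)$.
\end{proof}

\section{Taut maps}\label{sec-taut}

\subsection{Canonical maps from a standard tree}

Fix a basis $a_1,\dots,a_N$ of $F_N$. We define a \emph{standard} Grushko tree $U$, with vertex set $\Omega$ and base vertex $u_0$, and a map $f_S:U\to S$ to every free splitting $S$. The map is linear on edges, so we only specify it on $\Omega$. Base points of this kind are used in the proof that outer space is contractible \cite{GL07}.

If $k\ge1$, the graph $U/G$ has one vertex for each $G_i$. The vertex of $G_1$ is joined to each of the others and carries $N$ loops. The map $f_S$ sends a vertex to the unique fixed point of its stabilizer.

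If $k=0$, then $U$ is the Cayley tree, and $f_S(u_0)$ is the unique point $x$ such that
\begin{equation}\label{base}
[x,a_2x]\cap C_S(a_1)=\{x\}.
\end{equation}
Explicitly, if $C(a_1)$ and $C(a_2)$ are disjoint, then $x$ is the endpoint in $C(a_1)$ of their bridge. Otherwise they meet in a compact segment, and $x$ is its last point in the direction of translation of $a_2$.

In both cases $f_S(\Omega)$ consists of vertices. If $S$ is Grushko, then $f_S$ is an optimal morphism.

\begin{lemma}\label{natural}
~
\begin{enumerate}
\item If $q:\widehat S\to S$ is a collapse, then $q\circ f_{\widehat S}=f_S$ on $\Omega$.
\item Let $A$ be a simplicial tree, and let $f:\Omega\to A$ be an equivariant map whose image has convex hull $A$. Let $p:A\to S$ send edges onto edgelets, with $p\circ f=f_S$. Assume that $p$ is injective on $[f(u),f(u')]$ for every edge $uu'$ of $U$. Then $A$ is a free splitting, and $f=f_A$ on $\Omega$.
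\end{enumerate}
\end{lemma}

\begin{proof}
(1) Collapses preserve fixed points, and they preserve condition \eqref{base}.

(2) The tree $A$ is cocompact and has trivial edge stabilizers. If $k=0$, then $p$ is injective on $[f(u_0),a_1f(u_0)]$, so $f(u_0)\in C_A(a_1)$ and $p$ maps $C_A(a_1)$ bijectively to $C_S(a_1)$. Hence $f(u_0)$ satisfies \eqref{base}. In all cases, a point of $f(\Omega)$ has nontrivial stabilizer or lies on an axis, so it is not a leaf. Therefore $A$ has no leaf, and is minimal.
\end{proof}

\begin{de}
A map $p:V\to S$ between free splittings is \emph{taut} if it is simplicial after subdividing (edgelets may map to points), satisfies $p\circ f_V=f_S$ on $\Omega$, and preserves alignment on $f_V(e)$ for every edge $e$ of $U$.
\end{de}

The maps $f_S$ are taut, and so are compositions of taut maps. By Lemma \ref{natural}, collapses are taut, and all maps in a folding sequence of a taut morphism are taut maps between free splittings. A taut map preserves alignment on each edge.

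For an edge $e$ of $S$, let $\Pi(e)$ be the set of edges of $U$ whose $f_S$-image contains $e$. It is nonempty, and it is finite because $e$ has trivial stabilizer. Two points $f_S(u),f_S(u')$ are separated by $e$ if and only if $[u,u']$ contains an odd number of edges of $\Pi(e)$. Distinct edges cut $f_S(\Omega)$ differently, and this set spans $S$. So \emph{the family of sets $\Pi(e)$ determines $S$}. If $p$ is taut and $p(e)$ overlaps an edge $e'$, then
\begin{equation}\label{inclusion}
\Pi(e)\subseteq\Pi(e'),
\end{equation}
with equality if $p$ is a collapse.

Let $|g|$ be the number of edges in $[u_0,gu_0]$.

\begin{lemma}\label{length}
Let $S\in\OO$, and let $V$ lie on a continuous folding path of $f_S$. For all $g\in G$,
$$\|g\|_V-2|g|\vol(V)\le\|g\|_S\le\|g\|_V.$$
In particular, if the bridge from $C_V(g)$ to $C_V(h)$ contains at least $|gh|+1$ edges from each orbit, then the distance from $C_S(g)$ to $C_S(h)$ is at least $\vol(V)$.
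\end{lemma}

\begin{proof}
The tree $V$ is Grushko. Put $x=f_V(u_0)$. The segment $[x,g^nx]$ is covered by the images of $n|g|$ edges of $U$. So it is a concatenation of at most $n|g|$ segments that embed isometrically in $S$. By bounded cancellation, each junction costs at most $2\vol(V)$. Divide by $n$ and let $n\to\infty$. The last assertion follows from (C2).
\end{proof}

\subsection{An edge over two arcs}

The next statement is a variant of \cite[Lemma A.4]{BF14b}, and a weak form of Handel and Mosher's Two Over All Theorem (see \cite{HM26}).

\begin{prop}\label{two}
There is $L_0$ with the following property. Let $p:V\to S$ be taut, with $d(V,S)\ge L_0$, and let $I_1,I_2\subseteq S$ be arcs. Then the image of some edge of $V$ overlaps a translate of $I_1$ and a translate of $I_2$.
\end{prop}

\begin{proof}
Assume that there is no such edge; we bound $d(V,S)$. Subdivide so that $p$ is simplicial and each $I_j$ contains an edgelet. These two edgelets are in distinct orbits, which we color red and blue. Collapse all other edgelets of $S$, and all edgelets of $V$ that do not map onto a colored one. This moves $V$ and $S$ by at most $1$, and makes $p$ a taut morphism between colored trees.

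Call a vertex \emph{mixed} if it is incident to both colors. By our assumption, every mixed vertex of the source is the image of a vertex of the original tree $V$. So there are at most $m_0$ orbits of them.

Fold in rounds: perform red folds until none is available, then blue folds until none is available, and so on. During a red round, the free splitting obtained by collapsing the red edgelets does not change, and likewise for blue. So a round moves by at most $2$ in $FS$, and it remains to bound the number of rounds.

During a blue round, a vertex with no blue edgelet is identified with no other vertex. Hence the mixed vertices at the end of the round are exactly the images of those at its beginning. The same is true for red rounds. Suppose that a blue round comes between two nonempty red rounds. It has made a red fold available, so it has identified two distinct vertices carrying red edgelets, and both were mixed. Then either the number of orbits of mixed vertices drops, or the stabilizer of one of them increases strictly. These stabilizers are free factors, so this happens at most $m_0(k+N+1)$ times.
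\end{proof}

\subsection{Moving the endpoint of a folding path}

\begin{prop}\label{descendant}
For every integer $R\ge0$ there is $L(R)$ with the following property. Let $p:V\to S$ be taut, with $d(V,S)\ge L(R)$, and let $X$ be a free splitting with $d(S,X)\le R$. Then $\Pi(e)\subseteq\Pi(e')$ for some edge $e$ of $V$ and some edge $e'$ of $X$.
\end{prop}

\begin{proof}
For $R=0$, this follows from \eqref{inclusion} with $L(0)=0$. We argue by induction, with $L(R):=L(R-1)+L_0+5$. Let $S'$ be adjacent or equal to $S$, with $d(S',X)\le R-1$. If $S'$ is a collapse of $S$, apply the induction hypothesis to the composition $V\to S'$. So assume that there is a collapse $q:S'\to S$.

Let $\overline V$ be obtained from $V$ by collapsing the edgelets on which $p$ is constant, and let $\overline p:\overline V\to S$ be the induced morphism. Consider the fiber product
$$A:=\{(v,x)\in\overline V\times S'\mid \overline p(v)=q(x)\}.$$
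It is the simplicial tree obtained from a subdivision of $\overline V$ by replacing each vertex $v$ by $q^{-1}(\overline p(v))$. The projection $A\to S'$ sends edgelets onto edgelets. It is injective over any segment of $\overline V$ on which $\overline p$ is injective. By Lemma \ref{natural}, the pair $(f_{\overline V},f_{S'})$ maps $\Omega$ into $A$, the convex hull $V'$ of its image is a free splitting, and the projection $p':V'\to S'$ is a taut morphism. The other projection $V'\to\overline V$ is a collapse, so $d(V',S')\ge L(R)-3$.

Choose a term $V_1$ of a folding sequence of $p'$ with $L_0\le d(V',V_1)\le L_0+2$. Then $d(V_1,S')\ge L(R-1)$. By induction there are edges $e_1$ of $V_1$ and $e'$ of $X$ with $\Pi(e_1)\subseteq\Pi(e')$. Let $I\subseteq V_1$ be an arc that embeds in $S$ under the composition $V_1\to S'\to S$.

Proposition \ref{two} gives an edge $e_0$ of $V'$ whose image overlaps $e_1$ and a translate of $I$. The first property gives $\Pi(e_0)\subseteq\Pi(e')$. The second shows that $e_0$ has nondegenerate image in $S$, hence in $\overline V$. As $\overline V$ is a collapse of both $V'$ and $V$, it follows that $\Pi(e_0)=\Pi(e)$ for some edge $e$ of $V$.
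\end{proof}

\section{The Gromov boundary of the graph of free splittings}\label{sec-boundary}

Gromov products are based at $U$.

\paragraph{Definition of $\partial\phi$.}

\begin{prop}\label{definition}
For every $T\in\M$, there is a unique point $\partial\phi(T)\in\bd FS$ such that a sequence of free splittings converges to $\partial\phi(T)$ if and only if it converges to $T$ in the separation topology.
\end{prop}

\begin{proof}
Given $R$, Corollary \ref{long} provides a neighborhood of $T$ that misses the ball of radius $R$ around $U$. Proposition \ref{convex} then gives $U_*$ such that $(U_*|S)\ge R-O(\delta)$ for all $S$ near $T$. Hence $(S|S')\ge R-O(\delta)$ for all $S,S'$ near $T$. So all sequences that converge to $T$ converge to one point $\xi\in\bd FS$. Such sequences exist because $\OO$ is dense in $\Ob$.

Conversely, let $S_n\to\xi$, and let $(g,h)\in D(T)$. By Proposition \ref{nesting}, we may replace $S_n$ by a Grushko refinement. Corollary \ref{long} gives a neighborhood $\V_{g,h}$ of $T$ in which the bridge from $C(g)$ to $C(h)$ contains at least $|gh|+1$ edges from each orbit. By Propositions \ref{nesting} and \ref{convex}, there is $U_*$ such that for $S_*$ near $T$, the $(\kappa+2\delta)$-neighborhood of a geodesic $[U_*,S_*]$ lies in $\V_{g,h}$.

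Fix such an $S_*$ with $(S_*|\xi)$ much larger than $d(U,U_*)$. For large $n$, thinness of the quadrilateral $U,U_*,S_*,S_n$ shows that $[U,S_n]$ passes within $2\delta$ of $[U_*,S_*]$. So a folding sequence of $f_{S_n}$ has a term in $\V_{g,h}$. Lemma \ref{length} gives $(g,h)\in D(S_n)$.
\end{proof}

\paragraph{The topology.}

\begin{prop}\label{open}
Let $T\in\M$ and $(g,h)\in D(T)$. There is an open neighborhood $\N$ of $\partial\phi(T)$ in $FS\cup\bd FS$ with the following property. Let $T'\in\Ob$, and assume that every sequence in $\OO$ converging to $T'$ in the axes topology eventually lies in $\N$. Then $(g,h)\in D(T')$.
\end{prop}

\begin{proof}
Let $\V_{g,h}$ be as in the previous proof. By Proposition \ref{definition}, we can choose $\N$ so that all free splittings in $\N$ belong to $\V_{g,h}$. By assumption, $T'$ has a neighborhood $\mathcal U$ in the axes topology with $\mathcal U\cap\OO\subseteq\N$.

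Let $S_n\in\OO$ converge to $T'$, and fix a small $\epsilon>0$. If $\vol(S_n)\ge\epsilon$, put $V_n=S_n$. Otherwise, let $V_n$ be a tree of volume $\epsilon$ on a continuous folding path of $f_{S_n}$. Such a tree exists for small $\epsilon$ and large $n$, because the path starts at volume at least $\|\gamma\|_{S_n}/|\gamma|$ for every $\gamma\neq1$.

By Lemma \ref{length}, the lengths $\|\gamma\|_{V_n}$ and $\|\gamma\|_{S_n}$ differ by at most $2|\gamma|\epsilon$. So if $\epsilon$ was chosen small enough, then $V_n\in\mathcal U$ for all large $n$, and hence $V_n\in\V_{g,h}$. By Lemma \ref{length} again, $C_{S_n}(g)$ and $C_{S_n}(h)$ are at distance at least $\epsilon$. This passes to the limit by (C2).
\end{proof}

\paragraph{The fibers.}

\begin{prop}\label{fibers}
For $T,T'\in\M$, the following are equivalent: (1) $\partial\phi(T)=\partial\phi(T')$; (2) $D(T)=D(T')$; (3) $T\sim T'$; (4) $T$ and $T'$ are compatible.
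\end{prop}

\begin{proof}
Propositions \ref{definition} and \ref{open} give $(1)\Rightarrow(2)$, and $(3)\Rightarrow(4)$ is clear. If (4) holds, then the standard common refinement $T+T'$ \cite[Section 3.6]{Hor16} has trivial arc stabilizers, so it lies in $\Ob$. A sequence in $\OO$ converging to it converges to both $T$ and $T'$ in the separation topology. This gives (1).

Assume (2). By Lemma \ref{stable}, the same relations $P|Q$ hold in $T$ and $T'$. In either tree, two disjoint compact segments, possibly reduced to points, are contained in disjoint hulls $[P]$ and $[Q]$. To see this, cut the tree between them and choose axes in suitable directions on each side.

Let $x\in T$. The closed subtrees $[P]_{T'}$ with $x\in[P]_T$ meet pairwise. Two of them have compact intersection: take two sets $P$ with two elements each, whose four axes are pairwise disjoint. By Helly's property for trees, all these subtrees have a common point $\pi(x)$. Define $\pi':T'\to T$ symmetrically.

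The point $\pi'\pi(x)$ lies in every hull containing $x$, so it equals $x$. Likewise $\pi\pi'$ is the identity. This holds whatever choices were made, so $\pi$ is unique, hence equivariant. If $y\notin[x,z]$, then enclosing $y$ and $[x,z]$ in disjoint hulls shows that $\pi(y)\notin[\pi(x),\pi(z)]$. The same is true for $\pi'$, so $\pi$ preserves alignment.
\end{proof}

\paragraph{Surjectivity of $\partial\phi$.}

We first represent every boundary point by an infinite sequence of taut maps.

\begin{prop}\label{ray}
For every $\xi\in\bd FS$, there is a sequence of taut maps $W_1\to W_2\to\cdots$ such that $W_j$ converges to $\xi$.
\end{prop}

\begin{proof}
Choose Grushko splittings $S_n\to\xi$, and a folding sequence of each $f_{S_n}$. Given $L$, let $V^j_n$ be the first term of the $n$th sequence at distance at least $jL$ from $U$; it exists for large $n$. By Theorem \ref{hyperbolic}, there is an integer $R$, depending only on $\delta$ and $\kappa$, such that for each $j$ we have $d(V^j_n,V^j_{n'})\le R$ for all large $n,n'$. Take $L=L(R)+2$.

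Apply Proposition \ref{descendant} to $V^j_n\to V^{j+1}_n$, with $X$ equal to one fixed $V^{j+1}_{n'}$. We find that for all large $n$, the tree $V_n^j$ has an edge $e$ such that $\Pi(e)$ is a subset of some $\Pi(e')$ with $e'$ in $X$. There are only finitely many orbits of such subsets.

Pass to a diagonal subsequence such that, for every $j$ and every finite set $\Pi$ of edges of $U$, the truth of the statement ``$\Pi=\Pi(e)$ for some edge $e$ of $V^j_n$'' is eventually independent of $n$. Let $\mathcal P^j$ be the family of sets for which it is eventually true. It consists of at most $m_0$ orbits, and it is nonempty by the previous paragraph. For large $n$, collapse all edges $e$ of $V^j_n$ with $\Pi(e)\notin\mathcal P^j$. The resulting free splitting $W_j$ is determined by $\mathcal P^j$, so it does not depend on $n$. It is close to the point at distance $jL$ from $U$ on $[U,S_n]$ for all large $n$. Hence $W_j\to\xi$.

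Suppose that an edge $e$ of $V^j_n$ has nondegenerate image in $W_{j+1}$. By \eqref{inclusion}, the set $\Pi(e)$ is contained in a member of $\mathcal P^{j+1}$. This leaves finitely many orbits of possibilities, so $\Pi(e)\in\mathcal P^j$ if $n$ is large. Therefore the taut map $V^j_n\to W_{j+1}$ factors through a taut map $W_j\to W_{j+1}$.
\end{proof}

\begin{prop}\label{surjective}
The map $\partial\phi:\M\to\bd FS$ is surjective.
\end{prop}

\begin{proof}
Let $\xi\in\bd FS$, and let $(W_j)$ be given by Proposition \ref{ray}. Postcompose each map $W_j\to W_{j+1}$ with a collapse $W_{j+1}\to W_{j+1}$ that stretches one edgelet of each edge over the whole edge. The maps remain taut, and now send vertices to vertices.

\emph{Step 1: we may assume that every edge is full.} Call an edge of $W_j$ \emph{full} if its image in some $W_l$ contains an edge from every orbit. The same is then true for all larger $l$.

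Every $W_j$ has a full edge. Indeed, choose $j=j_0<\dots<j_{m_0}$ with $d(W_{j_i},W_{j_{i+1}})\ge L_0$. Apply Proposition \ref{two} repeatedly, going backwards from $W_{j_{m_0}}$ and covering one more of its orbits of edges each time.

An edge whose image contains a full edge is full. So collapsing the non-full edges in every $W_j$ gives a new sequence of taut maps converging to $\xi$, in which all edges are full. We keep the notation $W_j$, and make the maps injective on edges.

\emph{Step 2: the limit tree.} Give equal lengths to the edges of $W_l$, pull this metric back to $W_j$ for $j\le l$, and normalize so that $\vol(W_1)=1$. A diagonal limit as $l\to\infty$ gives nonnegative lengths on all the $W_j$, each edge having the same length as its image. Every $W_l$ has an edge of positive length. By fullness, all edges have positive length.

We claim that $\vol(W_j)\to0$. Given $j$, some edge of $W_j$ maps over at least two edges of some $W_l$. Otherwise, every $W_l$ would be obtained from $W_j$ by at most $m_0$ folds. Both of these edges are full, so $\vol(W_{l'})\le\frac12\vol(W_j)$ for large $l'$. This proves the claim.

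The metrics of the $W_j$ pull back to a nonincreasing sequence of pseudometrics on $W_1$. Its limit defines a tree $T$. There are surjections $W_j\to T$ that are isometric on edges, and $\|g\|_{W_j}\to\|g\|_T$ for all $g$. For large $j$, an edge of $W_1$ maps over two coherently oriented edges of $W_j$ in the same orbit. So $T$ has a hyperbolic element.

Let $J\subseteq T$ be an arc. It contains the image of a subarc of an edge of $W_1$. As volumes tend to $0$, it contains the image of an edge of some $W_j$. By fullness,
\begin{equation}\label{cover}
\text{for all large $l$, every edge of $W_l$ maps into a translate of $J$.}
\end{equation}
Hence every segment of $T$ is covered by finitely many translates of $J$. Taking $J$ in an axis shows that $T$ is minimal. So $T$ is a mixing tree in $\Ob$, and $W_j\to T$ in the axes topology.

\emph{Step 3: $T$ is filling.} Otherwise, by Proposition \ref{overlap}, some $H_J$ fixes a vertex $v$ of a free splitting $S$. Let \eqref{cover} hold for all $l\ge l_0$. For such $l$, label an edge of $W_l$ by $\gamma v$ if it maps into $\gamma J$. This is well defined and equivariant, and the maps $W_{l_0}\to W_l$ preserve labels. Apply Lemma \ref{blowup} to the covering of $W_l$ by its edges. We get a tree $B_l$ whose minimal subtree is within distance $2$ of $W_l$.

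If $w'\in W_l$ is the image of a vertex $w$ of $W_{l_0}$, then $Z_w\subseteq Z_{w'}$. An edge of $W_{l_0}$ maps to a path with constant label, which defines a single point of $B_l$. So these inclusions define a simplicial map $B_{l_0}\to B_l$.

Fix a simplicial map to $B_{l_0}$ from a subdivision of $U$ with $c$ orbits of edgelets. Its image in $B_l$ contains the minimal subtree, which therefore has at most $c$ orbits of edgelets. This subtree folds onto $S$ in at most $c$ steps. Hence $d(W_l,S)\le 2c+2$ for all $l\ge l_0$, contradicting $W_l\to\xi$.

Thus $T\in\M$, and Proposition \ref{definition} gives $\partial\phi(T)=\xi$.
\end{proof}

\paragraph{End of the proof.}

\begin{proof}[Proof of Theorem \ref{main}]
Existence and uniqueness of $\partial\phi$ are Proposition \ref{definition}, and equivariance follows. Assertion (2) is Proposition \ref{fibers}. Assertion (3) follows from Propositions \ref{definition} and \ref{open}. By Propositions \ref{fibers} and \ref{surjective}, the induced map on $\M/{\sim}$ is a bijection.

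Let $\N$ be a closed neighborhood of $\partial\phi(T)$. By Proposition \ref{definition}, there is a basic open set $\V\ni T$ whose free splittings all lie in $\N$. Approximating a tree $T'\in\M\cap\V$ by free splittings, we get $\partial\phi(T')\in\N$. So $\partial\phi$ is continuous. Conversely, let $(g,h)\in D(T)$, and let $\N$ be given by Proposition \ref{open}. Every $T'\in\M$ with $\partial\phi(T')\in\N$ satisfies $(g,h)\in D(T')$. So the inverse is continuous.
\end{proof}

\paragraph{Comparison with the graphs of cyclic splittings.}

\begin{cor}\label{cyclic}
The space $\bd FZ$ (resp.\ $\bd FZ^{max}$) is homeomorphic to the subspace of $\M/{\sim}$ made of the trees that are compatible with no cyclic (resp.\ maximally-cyclic) splitting.
\end{cor}

\begin{proof}
The map $FS\to FZ$ is Lipschitz and coarsely onto, and it sends geodesics uniformly close to geodesics \cite[Theorem 2.3]{Hor16}. By \cite[Theorem 3.2]{DT}, it extends continuously to a homeomorphism onto $\bd FZ$ from the set of endpoints of the rays in $FS$ with unbounded image.

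By \cite[Proposition 4.3 and Theorem 7.1]{Hor16}, every mixing tree $T$ compatible with no cyclic splitting defines a point of $\bd FZ$, namely the limit of any sequence $S_n\in\OO$ converging to $T$. Every point of $\bd FZ$ arises in this way. The geodesics $[S_n,S_m]$ have images far from the base point of $FZ$ when $n,m$ are large. So rays to $\partial\phi(T)$ have unbounded image, and the homeomorphism sends $\partial\phi(T)$ to the point defined by $T$. The argument for $FZ^{max}$ is identical.
\end{proof}

In Theorem \ref{main}, the separation topology cannot be replaced by the axes topology.

\begin{ex}\label{not-quotient}
Write $F_4=\pi_1(\Sigma)$, where $\Sigma$ has genus two and one boundary component. Let $c$ be a curve that cuts off a one-holed torus, and let $\Sigma_1$ be the other side of $c$. The tree $T$ dual to an arational measured lamination $\mu$ of $\Sigma_1$ is filling \cite[Section 4.6.3]{Hor16}. The Dehn twist $\tau$ about $c$ fixes $T$. It also fixes a free splitting, dual to an arc in $\Sigma_1$.

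Choose uniquely ergodic arational laminations $\mu_n$ of $\Sigma$ converging to $\mu$, with dual trees $T_n$. Then $\partial\phi(T_n)\to\partial\phi(T)$. Basing Gromov products at the fixed splitting shows that $\partial\phi(\tau^{m_n}T_n)\to\partial\phi(T)$ for any exponents $m_n$. Choose these so that $\tau^{m_n}\mu_n$ converges projectively to $c$.

By Skora's theorem \cite{Sko} and unique ergodicity, the $\sim$-class of $\tau^{m_n}T_n$ is a single projective class. These classes accumulate only on the simplicial tree dual to $c$. Their union is therefore saturated and closed in $\M$ for the axes topology, but its image in $\bd FS_4$ is not closed.
\end{ex}

\section{The dimension of the boundary}\label{sec-dim}

Put $Z:=\bd FS$, with a visual metric $d_Z$. By Theorem \ref{main}, it is separable. We refer to \cite{Eng} for dimension theory.

\subsection{The boundary is countable-dimensional}

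\begin{prop}\label{countable}
The space $Z$ is a countable union of zero-dimensional subspaces.
\end{prop}

\begin{proof}
Call a point of $T\in\M$ \emph{special} if it has valence at least $4$ or nontrivial stabilizer. Choose representatives $x_1,\dots,x_p$ of the orbits of special points, with stabilizers $H_i$. For each direction $\mathfrak d$ at $x_i$, choose an element $a_{\mathfrak d}$ with axis in $\mathfrak d$. We do this $H_i$-equivariantly, which is possible as $H_i$ permutes the directions freely. Let $A_i$ be the set of these elements, and call the list $(H_i,A_i)_{i\le p}$ a \emph{signature} of $T$.

Each $H_i$ has finite Kurosh rank, and it contains every conjugate of a $G_j$ that it meets nontrivially. So it is generated by finitely many such conjugates and finitely many other elements. Each $A_i$ is a finite union of $H_i$-conjugacy classes. Hence there are countably many signatures.

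It is enough to prove that, among trees with a given signature, the condition $(g,h)\notin D(T)$ is open. Indeed, the corresponding subspace of $Z$ then has a subbasis of clopen sets. So let $g,h\ne1$ with $(g,h)\notin D(T)$. Let $T'$ be near $T$ and have the same signature, with special points $x'_i$. We use Lemma \ref{stable}, and the fact that a hull $[P]$ meets $C(g)$ as soon as $P$ contains both $b$ and $gbg^{-1}$ for some $b$, by (C1).

Suppose first that $C_T(g)$ and $C_T(h)$ overlap. Cut $T$ inside the overlap, and orient $g$ and $h$ so that they translate towards the same half. Choose $b$ with axis in the interior of this half, and $b'$ with axis in the interior of the other. Then
$$\{b,\,gbg^{-1},\,hbh^{-1}\}\,|\,\{b',\,g^{-1}b'g,\,h^{-1}b'h\}$$
in $T$, hence in $T'$. Both $C_{T'}(g)$ and $C_{T'}(h)$ meet both hulls, so they intersect.

Otherwise $C_T(g)\cap C_T(h)$ is a single point. This point is special, and after conjugating we may assume that it is $x_i$. We show that $x'_i\in C_{T'}(g)$; the same argument applies to $h$. If $g$ is elliptic, then $g\in H_i$ and we are done.

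If $g$ is hyperbolic, let $\mathfrak d$ be either of the two directions at $x_i$ along its axis, and orient $g$ so that $g\mathfrak d\subseteq\mathfrak d$. Put $P=\{a_{\mathfrak d},ga_{\mathfrak d}g^{-1}\}$. Let $Q$ consist of one nontrivial element of $H_i$ if there is one, and otherwise of two elements of $A_i\smallsetminus\{a_{\mathfrak d}\}$. Then $P|Q$ in $T$, hence in $T'$, and $x_i'\in[Q]_{T'}$. So $[P]_{T'}$ lies in the direction at $x'_i$ containing the axis of $a_{\mathfrak d}$, and $C_{T'}(g)$ meets this direction. Thus $C_{T'}(g)$ meets two directions at $x'_i$, and contains $x'_i$.
\end{proof}

\subsection{Maps to outer space}

Let $P\OO$ be projectivized outer space, with the weak topology of its simplices. A Grushko splitting has at most $3N+2k-3$ orbits of edges. It has at least $N+k-1$ if $k\ge1$, and at least $N$ if $k=0$. So a chain of Grushko splittings under refinement has at most $s+1$ terms.

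Consider the open stars of the barycenters of the simplices of $P\OO$, in the barycentric subdivision. They cover $P\OO$, and no point lies in more than $s+1$ of them. Each star consists of refinements of the splitting at its center.

We call any $\Out(G,\F)$-translate of $U$ a \emph{standard tree}. Standard trees are coarsely dense in $FS$. The next lemma is the contraction of Skora and Guirardel--Levitt \cite{GL07}.

\begin{lemma}\label{contraction}
For every standard tree $U'$, there is a homotopy $H_{U'}:P\OO\times[0,1]\to P\OO$ from the identity to a constant map with value $U'$, such that each path $H_{U'}(S,\cdot)$ stays within $\kappa$ of every geodesic from $U'$ to $S$.
\end{lemma}

\begin{proof}
We may take $U'=U$. Run backwards along the canonical folding path of $f_S$ defined in \cite[Section 3]{GL07}, then move linearly to a fixed metric on $U$. The intermediate trees are Grushko \cite[Proposition 1.1]{Hor16}, and Theorem \ref{hyperbolic} gives the distance bound.

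By Lemma \ref{natural}, the morphism $f_S$ varies continuously as $S$ ranges over a simplex and its faces in $P\OO$. The canonical path depends continuously on the morphism, for the axes topology \cite[Proposition 3.4]{GL07}. By \eqref{inclusion}, the paths arising from one simplex meet only finitely many simplices. Each closed cone of metrics embeds linearly in $\mathbb R^G$, so the axes and weak topologies agree on a finite union of simplices.
\end{proof}

By hyperbolicity, we can fix a constant $C$ with the following two properties.
\begin{itemize}
\item[(a)] If $S$ is within $\kappa$ of a geodesic from $S_1$ to $S_2$, then $(S|\xi)\ge\min_i(S_i|\xi)-C$ for all $\xi\in Z$, and $d(U,S)\le\max_i d(U,S_i)+C$.
\item[(b)] For $\xi\in Z$ and $r\ge0$, there is a standard tree $U'$ with $d(U,U')\le r+C$ and $(U'|\xi')\ge r$ for all $\xi'$ in a neighborhood of $\xi$.
\end{itemize}

\begin{lemma}\label{nerve}
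Let $Y$ be a separable metric space which is the union of zero-dimensional subspaces $Y_m$, $m\ge1$. Let $\zeta:Y\to Z$ and $r:Y\to[0,\infty)$ be continuous. There is an open cover $\mathcal W$ of $Y$, of multiplicity at most $s+1$, and a free splitting $S_W$ for each $W\in\mathcal W$, such that
$$(S_W|\zeta(y))\ge r(y)-1\quad\text{for all }y\in W.$$
If $Y_m$ is empty for $m>m_1$, then also $d(U,S_W)\le r(y)+C'$ for all $y\in W$, where $C'$ depends only on $m_1$ and $C$.
\end{lemma}

\begin{proof}
Fix $m$. By (b), the space $Y$ is covered by open sets $O$, each with a standard tree $U_O$ such that
$$(U_O|\zeta(y))\ge r(y)+Cm\quad\text{and}\quad d(U,U_O)\le r(y)+C(m+1)+2\quad\text{for all }y\in O.$$
As $Y_m$ is zero-dimensional, we can cover it by a family of pairwise disjoint open sets of this kind. We say that they have \emph{color} $m$. Let $K$ be the nerve of the union of these families; the vertices of a simplex of $K$ have distinct colors. A locally finite partition of unity gives a continuous map $\nu:Y\to K$, such that $y\in O$ for every vertex $O$ of the simplex carrying $\nu(y)$.

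Define $\theta:K\to P\OO$ by induction on the skeleta, starting with $\theta(O)=U_O$. View a simplex as the cone from its vertex $O$ of least color over the opposite face. For $x$ in that face, put
$$\theta((1-t)x+tO):=H_{U_O}(\theta(x),t).$$
This agrees with the definition on all proper faces, so $\theta$ is continuous.

Let $y$ belong to all vertices of a simplex $\sigma$, and let $m$ be their least color. We claim that $(\theta(x)|\zeta(y))\ge r(y)+C(m-1)$ for all $x\in\sigma$. By induction, this Gromov product is at least $r(y)+Cm$ on the face opposite to $O$, and the same bound holds at $O$. So the claim follows from (a). Similarly, if only $m_1$ colors occur, then $d(U,\theta(x))\le r(y)+C(2m_1+1)+2$.

Let $\mathcal W$ be the preimage under $\theta\circ\nu$ of the cover of $P\OO$ by stars, and let $S_W$ be the center of the star corresponding to $W$.
\end{proof}

\subsection{Proof of Theorem \ref{dimension}}

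\paragraph{The upper bound.}

By Corollary \ref{cyclic}, it is enough to bound $\dim Z$. We first show that $\dim Z\le s$. Given an open cover of $Z$, choose a $1$-Lipschitz function $\epsilon:Z\to(0,1]$ such that each ball $B(\xi,\epsilon(\xi))$ lies in a member of the cover. By Proposition \ref{countable}, we can apply Lemma \ref{nerve} with $Y=Z$, $\zeta=\mathrm{id}$ and $r=A/\epsilon$, where $A$ is a large constant.

Let $\xi,\xi'$ lie in the same $W\in\mathcal W$, and put $\epsilon_+=\max\{\epsilon(\xi),\epsilon(\xi')\}$. Then $(\xi|\xi')\ge A/\epsilon_+-O(1)$. As $d_Z$ decays exponentially with the Gromov product, for $A$ large enough we get
\begin{equation}\label{small}
d_Z(\xi,\xi')\le\epsilon_+^2/A.
\end{equation}
In particular $\epsilon(\xi)$ and $\epsilon(\xi')$ differ by a factor at most $2$, and $d_Z(\xi,\xi')<\epsilon(\xi)$. So $\mathcal W$ refines the given cover, and $\dim Z\le s$.

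Now let $Y=Z\times[1,2]$. It has dimension at most $s+1$, so it is a union of $s+2$ zero-dimensional subspaces. Given an open cover of $Y$, choose $\epsilon$ as above so that, for the maximum metric, the ball of radius $\epsilon(\xi)$ around each $(\xi,t)$ lies in a member of the cover. Apply Lemma \ref{nerve} with $\zeta(\xi,t)=\xi$ and $r(\xi,t)=tA/\epsilon(\xi)$.

Let $(\xi,t)$ and $(\xi',t')$ lie in the same $W$. The estimate \eqref{small} still holds, and it implies $|A/\epsilon(\xi)-A/\epsilon(\xi')|\le2$. Both values of $r$ lie between $d(U,S_W)-C'$ and $d(U,S_W)+1$. Therefore
$$|t-t'|\le(C'+5)\,\epsilon(\xi)/A.$$
The constant $C'$ does not depend on $A$. So for large $A$, the cover $\mathcal W$ refines the given one, and $\dim Y\le s$. By Morita's theorem \cite{Mor}, we have $\dim(Z\times[1,2])=\dim Z+1$. Hence $\dim Z\le s-1$.

\paragraph{The lower bound when $N=0$.}

We use the construction in the proof of \cite[Proposition 4.7]{Hor16}. It writes $G$ as an amalgam of the $G_i$ with the fundamental group of a spherical orbifold having $k+1$ boundary components and cone points in total. To each minimal filling measured foliation $\mu$ of the orbifold, it associates a mixing tree $T_\mu$ that is compatible with no cyclic splitting. This tree is covered by copies of the tree dual to $\mu$, glued at the fixed points of the $G_i$, and it depends continuously on $\mu$ in the axes topology.

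Foliations with the same support give equivalent trees. Conversely, if $T_\mu$ and $T_{\mu'}$ are compatible, then so are the trees dual to $\mu$ and $\mu'$. The foliations then have zero intersection number \cite{Gui05}, so they have the same support.

By Corollary \ref{cyclic}, we obtain a continuous injection into $\bd FZ$ from the space of ending laminations of the sphere with $k+1$ punctures. By Gabai's theorem \cite[Theorem 0.2]{Gab}, this is the N\"obeling space of dimension $k-3$, which contains a cube of that dimension. The cube is compact, so it embeds in $\bd FZ\subseteq\bd FZ^{max}\subseteq\bd FS$. \qed

\end{document}
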